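\documentclass[a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\setlist[enumerate]{itemsep=0.1cm,label=\upshape(\alph*)}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Convention}[Theorem]{Convention}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathbf{C}}
\newcommand{\cD}{\mathbf{D}}
\newcommand{\cT}{\mathbf{T}}
\newcommand{\cA}{\mathbf{A}}
\newcommand{\Rep}{\mathbf{Rep}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
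\newcommand{\id}{\mathrm{id}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sX}{\mathsf{X}}

\begin{document}
\title{Cells, supergroups and asymptotics in symmetric monoidal categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotics of the number of summands in tensor powers for every object of moderate growth in a rigid symmetric category over $\C$ with finite dimensional morphism spaces. For an arbitrary object, this number is either at least $\sqrt{n!}$ or asymptotic to $h(n)n^{-u/2}\beta^{n}$, with $\beta$ and $u$ integers and $h$ periodic. Our main tool is a version of Deligne's theorem for categories that need not be abelian. In the second case the object generates only finitely many thick tensor ideals, and each layer consists of the projective modules of a quasireductive supergroup.
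\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Growth problems}

Let $\cC$ be a rigid symmetric monoidal category over $\C$ that is additive, idempotent complete and has finite dimensional morphism spaces. We do not ask $\cC$ to be abelian. For $X\in\cC$ put
\[
b_{n}:=\text{the number of indecomposable summands of $X^{\otimes n}$, with multiplicities}.
\]

\begin{Question}\label{Q:Main}
Lacabanne, Tubbenhauer and Vaz \cite{LTV} attach three problems to such a sequence.
\begin{enumerate}
\item At which exponential rate does $b_{n}$ grow?
\item Is there a simple expression $a_{n}$ with $b_{n}\sim a_{n}$?
\item How fast does $b_{n}/a_{n}$ tend to $1$?
\end{enumerate}
\end{Question}

They treat all three when the random walk on the indecomposable objects is positively recurrent in a strong sense. In their examples this happens because a finite set of indecomposables absorbs the walk. Outside of this setting, \cite{CEOT} proposes the shape $b_{n}\sim h(n)n^{\tau}\beta^{n}$ and leaves open in which generality it holds.

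\begin{Example}\label{E:Intro}
Take supermodules over the exterior algebra on two odd primitive generators, and let $X$ be the three dimensional radical of the regular module. Then $X^{\otimes n}$ is the sum of an indecomposable of dimension $2n+1$ and of free modules. Thus $b_{n}=\frac{1}{4}(3^{n}-2n+3)$.

The indecomposables come in two layers. The syzygies of the trivial module multiply, modulo free modules, like the characters of $\C^{\times}$, and they contribute $1$ to $b_{n}$. The free modules are the projective representations of a supergroup, and they contribute the leading term.
\end{Example}

We show that this picture is universal. Call two indecomposables equivalent if they generate the same thick tensor ideal, and call the equivalence classes \emph{cells}. A supergroup is \emph{quasireductive} if its even part is reductive.

\begin{Theorem}\label{T:Main}
Let $\cC$ be generated by $X\neq 0$ and its dual. Either $b_{n}\geq\sqrt{n!}$ for all $n$, or all of the following hold.
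\begin{enumerate}[label=\upshape(\roman*)]
\item There are only finitely many cells, and hence only finitely many thick tensor ideals.

\item For each cell $J$ there are a quasireductive supergroup $H_{J}$ and a tensor functor $F_{J}\colon\cC\to\Rep(H_{J})$ which identifies $J$ with the set of indecomposable projective $H_{J}$-modules and preserves their multiplicities.

\item We have
\[
b_{n}=\big(h(n)+O(n^{-1/2})\big)\cdot n^{-u/2}\cdot\beta^{n}.
\]
Here $\beta$ is the largest of the integers $\dim_{\C}F_{J}(X)$. Among the cells attaining $\beta$, the integer $u$ is the smallest number of positive roots of the even part of $H_{J}$. The function $h$ is positive and periodic.

\item If $X\cong X^{\ast}$, then the growth problem is recurrent if and only if, for every cell attaining $\beta$, the even part of $H_{J}$ is virtually a torus of rank at most two.
\end{enumerate}
\end{Theorem}

Parts (i) and (ii) are the structural heart of the paper. Part (iii) answers all of Question~\ref{Q:Main}, whether or not the walk is recurrent. We prove it cell by cell, with a formula for $h$, and the error term is sharp. We also show that every cell meets $X^{\otimes n}$ for some $n\leq\beta^{2}/4$, and that the number of nonisomorphic summands of $X^{\otimes n}$ grows at most polynomially.

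\subsection{Key examples}

The second alternative of Theorem~\ref{T:Main} holds in each of the following cases.
\begin{enumerate}
\item $X$ is any finite dimensional representation of any group, supergroup or Lie superalgebra. Here $\beta=\dim_{\C}X$. These categories are usually wild, and $H_{J}$ is usually not the group one started with.

\item $X$ is a perfect complex on a complex projective variety. Here $\beta$ is the largest total dimension of the cohomology of a derived fiber of $X$.

\item $X$ is a motive over $\C$ for homological equivalence, with complex coefficients. Here $\beta$ is the total Betti number. None of the standard conjectures is needed.
\end{enumerate}
The generators of Deligne's interpolation categories belong to the first alternative.

\subsection{Wrap up}

\begin{Remark}
The closest earlier results are as follows.
\begin{enumerate}
\item The exponential rate for representations of supergroups is due to \cite{COT}. The asymptotic formula for connected reductive groups is due to \cite{Bi} and \cite{CEO}, and \cite{La} gives the order of growth for all linearly reductive groups. For abelian symmetric tensor categories, \cite{CEO} finds the order of growth of the summands of nonzero categorical dimension. These summands form the cell of $\one$, which is in general an exponentially small part of $X^{\otimes n}$; see Example~\ref{E:Intro}.

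\item Part (iv) extends, for selfdual objects, the P{\'o}lya theorem of \cite{LTV} for completely reducible representations of groups.

\item Deligne's theorem \cite{De2} describes the abelian categories of moderate growth by supergroups. For objects that are sums of an even and an odd part, a reductive group was attached to the cell of $\one$ by Andr{\'e}--Kahn and O'Sullivan \cite{AK,OS1}. O'Sullivan \cite{OS2} embeds integral Schur finite categories into super Tannakian ones. To our knowledge, the finiteness of the set of cells and the description of all of them are new.
\end{enumerate}
\end{Remark}

\begin{Remark}
Several ideas in the proofs are borrowed. Encoding a category by an equivariant algebra over a general linear group, and then passing to a simple quotient, is O'Sullivan's method \cite{OS1,OS2}, which builds on \cite{Mag}. Dividing by a maximal ideal that spares a given cell comes from \cite{MM}, and realizing a minimal ideal by projective objects comes from \cite{BEO}. The way in which one projective summand takes over the tensor powers is familiar from finite groups, and Lemma~\ref{L:Generic} uses centralizer algebras in the style of \cite{LM}.
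\end{Remark}

\begin{Remark}
We prove nothing in prime characteristic, and nothing for categories without a symmetry, such as Soergel bimodules. In prime characteristic the theorem is false: tilting modules for $\mathrm{SL}_{2}$ have infinitely many cells, and the exponent of $n$ is transcendental \cite{CEOT}.
\end{Remark}

\section{The basic setting}

\begin{Convention}
Tensor functors are $\C$-linear and symmetric monoidal. A \emph{mixed tensor} in $X$ is a summand of a finite direct sum of tensor products of copies of $X$ and $X^{\ast}$, the empty product included. Throughout, $X\neq 0$ and every object of $\cC$ is a mixed tensor in $X$.

We write $(M:P)$ for the multiplicity of an indecomposable $P$ as a summand of $M$, and $b(M)$ for the total number of summands. Composition multiplicities are written $[M:L]$. The dimension of a super vector space is its total dimension.
\end{Convention}

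\begin{Definition}
The \emph{thick ideal} $\langle M\rangle$ consists of the summands of the objects $M\otimes Y$ with $Y\in\cC$. A \emph{cell} is a class of indecomposables, up to isomorphism, that generate the same thick ideal. We write $J\leq J'$ if $J'\subset\langle P\rangle$ for $P\in J$.
\end{Definition}

Thick ideals correspond to upward closed sets of cells. By a \emph{tensor ideal} we always mean an ideal of morphisms, that is, a family of subspaces closed under composing and tensoring with arbitrary morphisms.

For a partition $\pi$ let $S_{\pi}$ be the Schur functor, and let $f^{\pi}$ be the dimension of the Specht module. We call $X$ \emph{Schur finite} if $S_{\pi}(X)=0$ for some $\pi$.

\begin{Lemma}\label{L:Dichotomy}
If $X$ is not Schur finite, then $b_{n}\geq\sqrt{n!}$ for all $n$.
\end{Lemma}

\begin{proof}
We have $X^{\otimes n}\cong\bigoplus_{\pi\vdash n}S_{\pi}(X)^{\oplus f^{\pi}}$. Hence $b_{n}\geq\sum_{\pi}f^{\pi}\geq\big(\sum_{\pi}(f^{\pi})^{2}\big)^{1/2}=\sqrt{n!}$.
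\end{proof}

A \emph{supergroup} is, for us, a closed subgroup scheme $H\subset\GL(V)$ that contains the parity automorphism $z$ of the super vector space $V$. The category $\Rep(H)$ consists of the finite dimensional representations on which $z$ acts by the parity. Let $K$ be the even part of $H$, which may be disconnected, and let $\fh=\fk\oplus\fh_{\bar{1}}$ be the Lie superalgebra. An object of $\Rep(H)$ is the same as a $K$-module with a compatible action of $\fh$. Every object is a subquotient of a mixed tensor in $V$. We refer to \cite{Mas,Se} for these basics.

We use three results from the literature. In the first two, $V=\C^{p|q}$ and $\cT_{p|q}\subset\Rep(\GL(V))$ is the full subcategory of mixed tensors in $V$.

\begin{Proposition}\label{P:Quoted}
\leavevmode
\begin{enumerate}
\item The module $S_{\pi}(V)$ is nonzero if and only if $\pi$ lies in the $(p|q)$-\emph{hook}, meaning $\pi_{p+1}\leq q$. In this case it is simple, and its dimension is bounded by a polynomial in $|\pi|$. If $\pi$ moreover contains the rectangle $(q^{p})$, then $S_{\pi}(V)$ is projective with character
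\[
s_{\mu}(x_{1},\dots,x_{p})\,s_{\nu}(y_{1},\dots,y_{q})\prod_{i,j}(x_{i}+y_{j}),
\qquad\mu_{i}=\pi_{i}-q,\quad\nu_{j}=\pi'_{j}-p.
\]

\item Let $\cD$ be a category as in the introduction with $\End(\one)=\C$, and let $X\in\cD$ be Schur finite. Then there are $p,q\geq 0$ and a faithful tensor functor $\cT_{p|q}\to\cD$ with $V\mapsto X$.

\item Let $\cA$ be an abelian rigid symmetric category with an exact faithful tensor functor $\omega$ to finite dimensional super vector spaces. Assume that every object is a subquotient of a mixed tensor in $A\in\cA$. Then $\omega$ identifies $\cA$ with $\Rep(H)$ for a supergroup $H\subset\GL(\omega A)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\textit{(a).} See \cite{BR}. Projectivity holds because these modules are typical \cite{Ka}.

\textit{(b).} Let $t$ be the categorical dimension of $X$. There is a tensor functor from Deligne's category $\underline{\Rep}(\GL_{t})$ to $\cD$ that sends the generator to $X$ \cite[Section 10]{De3}. Its kernel is a proper tensor ideal, and it is nonzero since $X$ is Schur finite. By \cite[Section 7.2]{Co}, every such ideal is the kernel of the natural functor to $\Rep(\GL(\C^{p|q}))$ for some $p,q$ with $p-q=t$. That functor is full \cite{CW}, so the quotient by its kernel is $\cT_{p|q}$.

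\textit{(c).} This is super Tannakian reconstruction \cite[Section 8]{De1}.
\end{proof}

\begin{Lemma}\label{L:Projectives}
Assume that $H\subset\GL(V)$ has a nonzero projective $Q\in\Rep(H)$. Then $H$ is quasireductive and $\Rep(H)$ has enough projectives. Every projective is a summand of $Q\otimes T$ for a mixed tensor $T$ in $V$.
\end{Lemma}

\begin{proof}
Tensoring with $Q$ produces projectives and splits exact sequences. Any $M$ is a quotient of $Q\otimes Q^{\ast}\otimes M$, and $Q^{\ast}\otimes M$ is a subquotient of a mixed tensor $T$. So $Q\otimes Q^{\ast}\otimes M$ is a summand of $Q\otimes T$, which gives the last two claims.

Restriction to $K$ has an exact right adjoint, so $Q$ is projective over $K$. As we are in characteristic zero, the trivial $K$-module is a summand of $Q\otimes Q^{\ast}$. It is therefore projective, and $K$ is reductive.
\end{proof}

In particular, $\cT_{p|q}$ contains all projective $\GL(\C^{p|q})$-modules.

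\section{The dominating growth via supergroups}

From now on $X$ is Schur finite.

\begin{Theorem}\label{T:Structure}
For every cell $J$ there are a quasireductive supergroup $H_{J}\subset\GL(V_{J})$ and a tensor functor $F_{J}\colon\cC\to\Rep(H_{J})$ with $F_{J}(X)=V_{J}$, such that:
\begin{enumerate}
\item $F_{J}(M)\neq 0$ if and only if $J\subset\langle M\rangle$.

\item $F_{J}$ induces a bijection from $J$ to the isomorphism classes of indecomposable projective $H_{J}$-modules. For $P\in J$ and $M\in\cC$ we have $(M:P)=(F_{J}M:F_{J}P)$.

\item Projective $\GL(V_{J})$-modules restrict to projective $H_{J}$-modules.
\end{enumerate}
\end{Theorem}

\begin{proof}
Fix $P\in J$.

\textit{Step 1: A quotient category.} By Zorn's lemma, choose a tensor ideal that is maximal among those not containing $\id_{P}$. Let $\cD$ be the quotient of $\cC$ by it. Endomorphism algebras of indecomposables are local and finite dimensional. Hence an indecomposable of $\cC$ becomes zero or stays indecomposable, and the multiplicities of the surviving ones do not change. By construction,
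\begin{equation}\label{Eq:Minimal}
\text{every nonzero tensor ideal of $\cD$ contains $\id_{P}$.}
\end{equation}
The morphisms that factor through $\langle M\rangle$ form a tensor ideal. Therefore
\begin{equation}\label{Eq:Support}
M\neq 0\text{ in }\cD\iff P\in\langle M\rangle.
\end{equation}
If $0\neq f\in\End_{\cD}(\one)$, then the multiples of $f$ form a nonzero tensor ideal, so $f$ acts invertibly on $P$. Thus $\End_{\cD}(\one)$ is a finite dimensional commutative domain, and it equals $\C$.

Proposition~\ref{P:Quoted}.(b) now gives a faithful tensor functor $\Phi\colon\cT_{p|q}\to\cD$ with $\Phi(V)=X$. Put $G=\GL(V)$. Below, $T$ denotes objects of $\cT_{p|q}$, and $Q,Q'$ denote projective objects of $\Rep(G)$.

Every object of $\cD$ is a summand of some $\Phi T$. So the summands of the objects $\Phi Q$ form a thick ideal $\mathbf{P}\subset\cD$, which is closed under duals. It is nonzero because $\Phi$ is faithful, and so $P\in\mathbf{P}$ by \eqref{Eq:Support}.

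\textit{Step 2: An equivariant algebra.} The $Q$ are compact projective generators of the category of all rational $G$-modules. This category is therefore equivalent to the category of contravariant linear functors from the $Q$ to vector spaces. For $M\in\cD$ we can thus define a rational $G$-module $\Psi M$ by
\[
\Hom_{G}(Q,\Psi M)=\Hom_{\cD}(\Phi Q,M).
\]
Tensor products commute with colimits. So a $G$-map $A\otimes A'\to A''$ is the same as a natural bilinear family
\[
\Hom_{G}(Q,A)\times\Hom_{G}(Q',A')\to\Hom_{G}(Q\otimes Q',A'').
\]
Tensoring morphisms in $\cD$ hence defines associative and symmetric maps $\Psi M\otimes\Psi M'\to\Psi(M\otimes M')$. Applying $\Phi$ to morphisms defines maps $T\to\Psi\Phi T$, and for $T=\one$ this is a unit. Thus $B=\Psi(\one)$ is a supercommutative $G$-algebra, and each $\Psi M$ is an equivariant $B$-module.

The induced map $T\otimes\Psi M\to\Psi(\Phi T\otimes M)$ is an isomorphism, because on $\Hom_{G}(Q,-)$ it is the duality isomorphism
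\[
\Hom_{\cD}\big(\Phi(T^{\ast}\otimes Q),M\big)\cong\Hom_{\cD}(\Phi Q,\Phi T\otimes M).
\]
In particular $\Psi\Phi T\cong T\otimes B$. Passing to summands, we see that $\Psi$ is a tensor functor from $\cD$ to the category $\cA$ of equivariant $B$-modules that are finitely presented over $B$. Moreover, $\Hom_{\cA}(Q\otimes B,\Psi M)=\Hom_{G}(Q,\Psi M)=\Hom_{\cD}(\Phi Q,M)$. This gives
\begin{equation}\label{Eq:Full}
\Psi\colon\Hom_{\cD}(P',M)\xrightarrow{\ \cong\ }\Hom_{\cA}(\Psi P',\Psi M)\quad\text{for all }P'\in\mathbf{P},\ M\in\cD.
\end{equation}

\textit{Step 3: The algebra is simple.} By \eqref{Eq:Full} we have $\Psi P\neq 0$. The annihilator of $\Psi P$ is the kernel of the coevaluation $B\to\Psi P\otimes_{B}\Psi P^{\ast}$, so it is a proper $G$-stable ideal. Let $\fa$ be a maximal proper $G$-stable ideal containing it.

The module $\Psi P$ is finitely generated, so Nakayama's lemma at a maximal ideal containing $\fa$ gives $\Psi P/\fa\Psi P\neq 0$. Hence the kernel of the tensor functor $M\mapsto\Psi M/\fa\Psi M$ does not contain $\id_{P}$. By \eqref{Eq:Minimal} this functor is faithful.

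If $\fa\neq 0$, then there is a nonzero map $Q\to\fa$. It corresponds to a nonzero morphism $\Phi Q\to\one$ which the functor kills, a contradiction. So $\fa=0$. We conclude that $\Psi$ is faithful, and that $0$ and $B$ are the only $G$-stable ideals of $B$.

\textit{Step 4: The supergroup.} We claim that every $M\in\cA$ is projective over $B$.

Each of the countably many simple $G$-modules has finite multiplicity in $B$, so $B$ has countable dimension. Hence every maximal ideal $x$ of $B$ has residue field $\C$. The orbit map of $x$ is an equivariant algebra map $B\to\cO(G)$, whose composite with evaluation at $e\in G$ is evaluation at $x$. It is injective by Step 3.

The algebra $\cO(G)$ is the tensor product of a domain with an exterior algebra. So it embeds into its localization $\cO(G)_{e}$, and $B_{x}\to\cO(G)_{e}$ is an injective map of local rings.

Let $M(x)$ be the fiber of $M$ at $x$. The equivariant $\cO(G)$-module $M\otimes_{B}\cO(G)$ is isomorphic to $M(x)\otimes\cO(G)$, by the fundamental theorem on Hopf modules. Lift a homogeneous basis of $M(x)$ to a surjection $M(x)\otimes B_{x}\to M_{x}$. After extending scalars to $\cO(G)_{e}$, this is a surjection between free modules of the same finite rank, hence an isomorphism. Since $B_{x}\to\cO(G)_{e}$ is injective, the original surjection is injective as well. So $M$ is locally free and finitely presented, which proves the claim.

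Cokernels exist in $\cA$. As they are projective over $B$, every morphism of $\cA$ splits $B$-linearly. It follows that $\cA$ is abelian and rigid, and that $M\mapsto M(x)$ is an exact tensor functor. It is faithful, because the flat module $M$ embeds into $M\otimes_{B}\cO(G)\cong M(x)\otimes\cO(G)$.

Every object of $\cA$ is a quotient of some $Q\otimes B$, which is a mixed tensor in $V\otimes B$. By Proposition~\ref{P:Quoted}.(c) we get $\cA\cong\Rep(H)$ for a supergroup $H\subset G$. Under this equivalence $-\otimes B$ is restriction. The objects $Q\otimes B$ are projective in $\cA$, since $\Hom_{\cA}(Q\otimes B,-)=\Hom_{G}(Q,-)$. This proves (c), and $H$ is quasireductive by Lemma~\ref{L:Projectives}.

\textit{Step 5: Conclusion.} Put $H_{J}=H$ and $V_{J}=V$, and let $F_{J}$ be the composite $\cC\to\cD\to\cA$. Part (a) follows from \eqref{Eq:Support}, as $\Psi$ is faithful.

By \eqref{Eq:Full}, $\Psi$ is an equivalence from $\mathbf{P}$ to the projective objects of $\cA$. By Lemma~\ref{L:Projectives}, each of these is a summand of some $\Psi(P\otimes\Phi T)$. So $\mathbf{P}$ is the thick ideal of $\cD$ generated by $P$. By \eqref{Eq:Support} its indecomposables are exactly the elements of $J$.

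Finally, let $P'\in J$. The multiplicity $(M:P')$ is the rank of the composition pairing
\[
\Hom(M,P')\times\Hom(P',M)\to\End(P')/\mathrm{rad}=\C.
\]
By \eqref{Eq:Full} and duality, $\Psi$ is bijective on all three morphism spaces. This proves (b).
\end{proof}

Write $K_{J}$ for the even part of $H_{J}$, and put $\beta_{J}=\dim V_{J}$.

\begin{Theorem}\label{T:Finite}
There are only finitely many cells. With $\beta=\max_{J}\beta_{J}$ we have:
\begin{enumerate}
\item Every cell contains a summand of $X^{\otimes n}$ for some $n\leq\beta^{2}/4$.

\item $\lim_{n\to\infty}\sqrt[n]{b_{n}}=\beta$. This is the largest value of $p+q$ such that $S_{\pi}(X)\neq 0$ for all $\pi$ in the $(p|q)$-hook.

\item If $J<J'$, then $\beta_{J}<\beta_{J'}$.

\item The object $(\one\oplus X\oplus X^{\ast})^{\otimes n}$ has $O(n^{r})$ isomorphism classes of indecomposable summands, where $r=\max_{J}\mathrm{rank}\,K_{J}\leq\beta$.
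\end{enumerate}
\end{Theorem}

\begin{proof}
\textit{Finiteness and (a).} Fix $\sigma$ with $S_{\sigma}(X)=0$, and let $V_{J}\cong\C^{p|q}$. Then $S_{\sigma}(V_{J})=0$, so $\sigma_{p+1}>q$. This leaves finitely many possibilities for $(p,q)$.

By Proposition~\ref{P:Quoted}.(a) and Theorem~\ref{T:Structure}.(c), the module $F_{J}(S_{(q^{p})}X)=S_{(q^{p})}(V_{J})$ is nonzero and projective. By Theorem~\ref{T:Structure}.(b), the object $S_{(q^{p})}(X)$ has a summand in $J$. So every cell meets one of finitely many objects, and $pq\leq\beta^{2}/4$ gives (a).

\textit{(b).} At most $\beta_{J}^{n}$ summands of $X^{\otimes n}$ lie in $J$, so $b_{n}=O(\beta^{n})$. Conversely, take $J$ with $\beta_{J}=\beta$. We have $\beta^{n}=\sum_{\pi}f^{\pi}\dim S_{\pi}(V_{J})$, and $S_{\pi}(X)\neq 0$ whenever $S_{\pi}(V_{J})\neq 0$. Hence $\beta^{n}$ is at most $b_{n}$ times a polynomial in $n$. (This is the argument of \cite{COT}.)

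By Theorem~\ref{T:Structure}.(a), the set of $\pi$ with $S_{\pi}(X)\neq 0$ is the union of the hooks of the $V_{J}$. A hook contained in a finite union of hooks is contained in one of them, as one sees from a partition with very long rows and columns. This gives the second claim.

\textit{(c).} Let $J\leq J'$. Then $F_{J}(M)\neq 0$ implies $F_{J'}(M)\neq 0$. Applying this to all $S_{\pi}(M)$ shows that the hook of $F_{J}(M)$ lies in the hook of $F_{J'}(M)$. So $\dim F_{J}(M)\leq\dim F_{J'}(M)$ for every $M$.

Assume $\beta_{J}=\beta_{J'}$. Then equality holds for sums of tensor products of $X$ and $X^{\ast}$, and therefore for all their summands. Taking $M\in J'$ gives $F_{J}(M)\neq 0$, that is, $J'\leq J$.

\textit{(d).} A summand in $J$ corresponds to the projective cover of a simple $H_{J}$-module $L$ whose weights have norm $O(n)$. This $L$ is a quotient of the module induced from a simple $K_{J}^{\circ}$-module with highest weight of norm $O(n)$. There are $O(n^{r})$ such induced modules. Each has length at most $2^{\dim\fh_{\bar{1}}}[K_{J}:K_{J}^{\circ}]$, already over $K_{J}^{\circ}$.
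\end{proof}

Part (b) gives the values of $\beta$ in the key examples. Indeed, there the vanishing of $S_{\pi}(X)$ can be tested on the underlying super vector space, on the derived fibers, and on Betti cohomology, respectively.

\begin{Example}
Let $X$ be a representation of an ordinary group. Then $\one$ is a summand of $M\otimes M^{\ast}$ for every $M\neq 0$, so there is a single cell. The group $H_{J}$ is reductive, and we recover the envelope of \cite{AK,OS1}. For a unipotent Jordan block of size two it is $\mathrm{SL}_{2}$.
\end{Example}

\begin{Example}\label{E:Skyscraper}
Let $X=\cO_{x}$ be a skyscraper sheaf on a smooth projective curve, viewed as a perfect complex. Then $X\otimes X\cong X\oplus X[1]$ and $X^{\ast}\cong X[-1]$. The cells are $\{\cO\}$ and $J=\{\cO_{x}[i]\mid i\in\Z\}$. We have $V_{J}=\C^{1|1}$ and $K_{J}=\C^{\times}$, the odd part of $H_{J}$ is one dimensional, and $b_{n}=2^{n-1}$ for $n\geq 1$.
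\end{Example}

\section{Recurrent and transient cells}

In this section $X\cong X^{\ast}$. We recall the terminology of \cite{LTV}. The \emph{fusion graph} has the indecomposables as vertices, and $(X\otimes P:P')$ edges from $P$ to $P'$. Its strongly connected components are precisely the cells.

For $P\in J$ put $m_{n}=(X^{\otimes n}\otimes P:P)$. The \emph{Perron--Frobenius dimension} of $J$ is $\rho=\limsup_{n}\sqrt[n]{m_{n}}$. If $\rho>0$, then $J$ is \emph{recurrent} when $\sum_{n}m_{n}\rho^{-n}=\infty$, and \emph{positively recurrent} when $m_{n}\rho^{-n}$ does not tend to zero. None of this depends on $P$ \cite{VJ}.

A component is \emph{basic} if $\rho$ is maximal. A basic component is \emph{final} if no path leads from it to another basic one. The growth problem is (positively) recurrent if final basic components exist and all of them are (positively) recurrent.

\begin{Theorem}\label{T:Polya}
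Let $J$ be a cell with $\beta_{J}>0$.
\begin{enumerate}
\item The Perron--Frobenius dimension of $J$ is $\beta_{J}$. The final basic components are the cells with $\beta_{J}=\beta$.
\item $J$ is recurrent if and only if $K_{J}^{\circ}$ is a torus of rank at most two.
\item $J$ is positively recurrent if and only if $K_{J}$ is finite, if and only if $J$ is finite.
\end{enumerate}
\end{Theorem}

\begin{proof}
Write $V=V_{J}$ and $K=K_{J}$, and choose $P$ such that $F_{J}P$ is the projective cover of $\one$. Then
\[
m_{n}=\dim\Hom(V^{\otimes n}\otimes F_{J}P,\one)=[V^{\otimes n}:\one].
\]
Put $k_{n}=\dim(V^{\otimes n})^{K}$, so that $m_{n}\leq k_{n}$.

A simple $H_{J}$-module $L$ with $L^{K}\neq 0$ is a quotient of $U(\fh)\otimes_{U(\fk)}\one$, so there are finitely many such $L$. For each of them choose $i_{L}$ with $[V^{\otimes i_{L}}:L^{\ast}]\neq 0$. Then $[V^{\otimes n}:L]\leq m_{n+i_{L}}$, and we obtain
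\[
m_{n}\leq k_{n}\leq\sum_{L}\dim(L^{K})\,m_{n+i_{L}}.
\]

Now $k_{n}$ is the integral of $\chi^{n}$ over a maximal compact subgroup of $K$, where $\chi$ is the ordinary character of $V$. This character is real. As $V$ is faithful, $|\chi|$ attains its maximum $\beta_{J}$ only at the elements acting by $\pm 1$, and these maxima are nondegenerate. Laplace's method gives $k_{n}=O(n^{-\dim K/2}\beta_{J}^{n})$, with a matching lower bound for even $n$.

Hence $\rho=\beta_{J}$. The cell is recurrent exactly if $\dim K\leq 2$, and positively recurrent exactly if $\dim K=0$. A connected reductive group of dimension at most two is a torus, and $H_{J}$ has finitely many simple modules exactly if $K$ is finite. Basic components are final by Theorem~\ref{T:Finite}.(c).
\end{proof}

\begin{Example}
The selfdual object $X\oplus X^{\ast}$ gives a positively recurrent growth problem in Example~\ref{E:Intro}. In Example~\ref{E:Skyscraper} it gives one that is recurrent, but not positively recurrent.
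\end{Example}

\section{Asymptotics for all cells}

We drop the assumption that $X$ is selfdual. Fix a cell $J$ with $V_{J}\neq 0$, and let $b_{n}^{J}$ be the number of summands of $X^{\otimes n}$ in $J$. By Theorem~\ref{T:Structure}.(b), this is the number of projective summands of $V_{J}^{\otimes n}$. We write $H$, $K$ and $V$ for $H_{J}$, $K_{J}$ and $V_{J}$.

Let $Z\subset K$ be the group of elements that act on $V$ by scalars. It is central in $H$, and it is either finite or $\C^{\times}$. Put $K_{1}=K^{\circ}Z$. The left adjoint of restriction from $H$ to $K_{1}$ is
\[
I(W)=U(\fh)\otimes_{U(\fk)}\mathrm{Ind}_{K_{1}}^{K}W.
\]
Its values are projective, and $I(W)\otimes M\cong I(W\otimes M)$ for $M\in\Rep(H)$. Put
\[
\Lambda=I(\one),\qquad\dim\Lambda=2^{\dim\fh_{\bar{1}}}[K:K_{1}].
\]

Fix a maximal torus of $K^{\circ}$ with character lattice $\sX$, and a choice of positive roots. Let $u_{J}$ be the number of positive roots. Let $\sL\subset\sX$ be the lattice spanned by the differences of the weights of $V$. It contains the roots, because $\fk\subset V\otimes V^{\ast}$. Its corank is at most one, because the weights of $V$ span $\sX$.

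All weights of $V^{\otimes n}$ lie in the coset $\sL_{n}=n\mu_{0}+\sL$, where $\mu_{0}$ is any weight of $V$. For dominant $\lambda\in\sL_{n}$, let $L(\lambda,n)$ be the simple $K_{1}$-module of highest weight $\lambda$ on which $\zeta\in Z$ acts by $\zeta^{n}$. Put
\[
\kappa(\lambda,n)=b\big(I(L(\lambda,n))\big).
\]

\begin{Lemma}\label{L:Generic}
We have $1\leq\kappa\leq\dim\Lambda$. There are a nonzero polynomial $f$ on $\sX\otimes\C$, an integer $N\geq 1$ and a function $\tilde{\kappa}\colon\sX/N\sX\times\Z/N\Z\to\Z_{\geq 1}$ such that $\kappa(\lambda,n)=\tilde{\kappa}(\lambda,n)$ whenever $f(\lambda)\neq 0$.
\end{Lemma}

\begin{proof}
Write $L=L(\lambda,n)$ and $E=\bigwedge\fh_{\bar{1}}$. The number $\kappa(\lambda,n)$ is the sum of the dimensions of the simple modules of the algebra
\begin{equation}\label{Eq:End}
\End_{H}(I(L))\cong\Hom_{K^{\circ}}(L,I(L))\cong\bigoplus_{g\in K/K_{1}}\Hom_{K^{\circ}}(L,E\otimes{}^{g}L).
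\end{equation}
Each summand has dimension at most $\dim E$, which gives the bounds. We call $\lambda$ \emph{generic} if it avoids a suitable hypersurface, which we enlarge finitely many times.

Let $C$ be the centralizer of $K^{\circ}$ in $K$. If $g\notin K^{\circ}C$, then $g$ acts on highest weights by a nontrivial linear map $\lambda\mapsto g\lambda$. Its summand in \eqref{Eq:End} vanishes unless $\lambda-g\lambda$ is a weight of $E$. So it vanishes for generic $\lambda$.

Choose a finite subgroup $\Gamma\subset C$ that meets every component of $C$ \cite[Lemme 5.11]{BS}. Then $K^{\circ}C=K_{1}\Gamma$. The group $\Delta=\Gamma\cap K_{1}$ is central in $K_{1}\Gamma$ and acts on $L$ by a character $\psi$. Each element of $\Delta$ is a product of elements of finite order in $Z$ and in the center of $K^{\circ}$. Hence $\psi$ depends only on $(\lambda,n)$ modulo a fixed integer $N$.

Let $\mathcal{Z}$ be the center of $U(\fk)$, and consider the $\mathcal{Z}$-algebra
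\[
A_{\psi}=\big(U(\fh)^{K^{\circ}}\rtimes\Gamma\big)\big/\big(\delta-\psi(\delta)\mid\delta\in\Delta\big).
\]
Symmetrization gives an isomorphism $U(\fh)\cong E\otimes U(\fk)$ of $K^{\circ}$-modules and of right $U(\fk)$-modules. By Kostant's theorem \cite{Ko}, the space $(E\otimes U(\fk))^{K^{\circ}}$ is free over $\mathcal{Z}$ of rank $\dim E_{0}$, where $E_{0}$ is the zero weight space. So $A_{\psi}$ is free over $\mathcal{Z}$ of rank $[\Gamma:\Delta]\dim E_{0}$.

Let $\mathfrak{m}_{\lambda}\subset\mathcal{Z}$ be the annihilator of $L$. Sending $a$ to the map $v\mapsto a\otimes v$ from $L$ to $I(L)$ defines an antihomomorphism
\[
A_{\psi}/\mathfrak{m}_{\lambda}A_{\psi}\to\End_{H}(I(L)).
\]
The map $U(\fk)\to\End_{\C}(L)$ is onto, and taking $K^{\circ}$-invariants is exact. So the image consists of all summands of \eqref{Eq:End} with $g\in K_{1}\Gamma$, and the map is onto for generic $\lambda$. Away from finitely many hyperplanes parallel to the walls we have $\dim\Hom_{K^{\circ}}(L,E\otimes L)=\dim E_{0}$. Thus the map is bijective for generic $\lambda$.

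Over a finite extension of the fraction field of $\mathcal{Z}$, the algebra $A_{\psi}$ surjects with nilpotent kernel onto a product of matrix algebras. This surjection spreads out over a finite cover of a dense open subset of $\mathrm{Spec}\,\mathcal{Z}$. So the dimensions of the simple modules of $A_{\psi}/\mathfrak{m}_{\lambda}A_{\psi}$ are the same for all generic $\lambda$. Since there are finitely many $\psi$, the lemma follows.
\end{proof}

Let $\bar{\kappa}(n)\geq 1$ be the mean of $\tilde{\kappa}(-,n)$ over $\sL_{n}$. It is periodic in $n$, with period dividing $N$.

Give $\sL_{\R}=\sL\otimes\R$ the Lebesgue measure for which $\sL$ has covolume one. Choose a weight of $V$ at random, according to the multiplicities. Let $\omega$ be its mean, which is invariant under the Weyl group. Let $\gamma$ be the density of the centered Gaussian on $\sL_{\R}$ with the same covariance. Put
\[
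\phi=\prod_{\alpha>0}(-\partial_{\alpha})\,\gamma,\qquad
c_{J}=\int_{\text{dominant chamber of }\sL_{\R}}\phi.
\]

\begin{Theorem}\label{T:Asymptotic}
We have $c_{J}>0$, and
\[
b_{n}^{J}=\big(h_{J}(n)+O(n^{-1/2})\big)\cdot n^{-u_{J}/2}\cdot\beta_{J}^{n}
\qquad\text{with}\qquad
h_{J}(n)=\frac{c_{J}\cdot\bar{\kappa}(n)}{2^{\dim\fh_{\bar{1}}}[K:K_{1}]}.
\]
\end{Theorem}

\begin{proof}
Write $d=\beta_{J}$, $u=u_{J}$ and $r=\mathrm{rank}\,\sL$.

\textit{Step 1: An induced summand.} We claim that there are $k\geq 1$ and a nonzero summand $W$ of $V^{\otimes k}$ such that all indecomposable summands of $I(W)$ occur in $V^{\otimes k}$.

The kernel of the action of $H$ on $V\otimes V^{\ast}$ is $Z$, and $Z$ acts trivially on $\Lambda$. Also, $\one$ is a composition factor of $V\otimes V^{\ast}$. So there is an $s$ such that all composition factors of $\Lambda$ occur in $Y=(V\otimes V^{\ast})^{\otimes s}$.

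Take $W=S_{\pi}(V)$ and $k=|\pi|$, where $\pi$ is as in the last part of Proposition~\ref{P:Quoted}.(a) and all $\mu_{i}$ and $\nu_{j}$ exceed $s$. By Pieri's rule, the character of $Y\otimes W$ over $\GL(V)$ is a sum of characters of the same form. So its composition factors are projective modules $S_{\sigma}(V)$ with $|\sigma|=k$, and $Y\otimes W$ is their direct sum.

By Theorem~\ref{T:Structure}.(c), the module $W$ is projective over $H$. Hence $I(W)\cong\Lambda\otimes W$ is the direct sum of the $L\otimes W$, where $L$ runs over the composition factors of $\Lambda$. Each $L\otimes W$ is a summand of $Y\otimes W$. This proves the claim.

We now calculate in the split Grothendieck ring of $\Rep(H)$ with rational coefficients. For a small rational $\varepsilon>0$ we have $V^{k}=\varepsilon I(W)+R$, where $R$ is a nonnegative combination of summands of $V^{\otimes k}$. Put
\[
\theta=\dim R=d^{k}-\varepsilon\dim\Lambda\dim W<d^{k}.
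\]
With $t=\lfloor n/k\rfloor$, iterating the decomposition gives
\begin{equation}\label{Eq:Telescope}
V^{n}=\varepsilon\sum_{j=0}^{t-1}I\big(WR^{j}V^{n-k(j+1)}\big)+R^{t}V^{n-kt}.
\end{equation}

\textit{Step 2: A local limit estimate.} Let $a_{n}(\lambda)$ be the coefficient of $e^{\lambda}$ in $(\mathrm{ch}V/d)^{n}\prod_{\alpha>0}(1-e^{-\alpha})$. It is supported on $\sL_{n}$. For $\lambda\in\sL_{n}$ and $\xi=(\lambda-n\omega)/\sqrt{n}$ we have
\begin{equation}\label{Eq:Local}
a_{n}(\lambda)=n^{-(r+u)/2}\Big(\phi(\xi)+O\big(n^{-1/2}(1+|\xi|)^{-r-1}\big)\Big).
\end{equation}
This is the local limit theorem for differences, as used in \cite{Bi}. We recall the argument.

Apply Fourier inversion on the compact torus dual to $\sL$. The characteristic function of the centered random weight has modulus less than one away from the origin, since the differences of weights span $\sL$. Near the origin it equals $\exp(-\frac{1}{2}\mathrm{Var}(v)+O(|v|^{3}))$, and $1-e^{-i\alpha(v)}=i\alpha(v)+O(|v|^{2})$. After rescaling $v$ by $\sqrt{n}$, the integrand therefore differs from $n^{-u/2}\hat{\phi}$ by $O(n^{-(u+1)/2}e^{-c|v|^{2}})$ for some $c>0$. The same holds for its derivatives of order at most $r+1$. Integration by parts gives \eqref{Eq:Local}.

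For dominant $\lambda$, Weyl's character formula shows that $d^{n}a_{n}(\lambda)$ is a multiplicity. So $\phi\geq 0$ on the dominant chamber. Since $\phi$ is analytic and nonzero, $c_{J}>0$.

\textit{Step 3: A single term.} Let $n$ be large, let $1\leq l\leq n/2$, and let $U$ be a $K_{1}$-summand of $V^{\otimes l}$. We claim that, uniformly in $l$ and $U$,
\begin{equation}\label{Eq:Single}
b\big(I(U\otimes V^{\otimes(n-l)})\big)=\dim U\cdot d^{n-l}n^{-u/2}\big(c_{J}\bar{\kappa}(n)+O(ln^{-1/2})\big).
\end{equation}
By Weyl's character formula, the left side is $d^{n-l}$ times the sum of
\[
\sum_{\lambda\in\sL_{n}\text{ dominant}}a_{n-l}(\lambda-\eta)\,\kappa(\lambda,n)
\]
over the weights $\eta$ of $U$, with multiplicities. We have $|\eta|=O(l)$. We evaluate the displayed sum by \eqref{Eq:Local}, after two changes. Recall that $\kappa$ and $\tilde{\kappa}$ are bounded.

First, we replace $\kappa$ by $\tilde{\kappa}$. For large $n$, the polynomial $f$ does not vanish identically on the affine span of $\sL_{n}$. Indeed, these spans are either the whole space or pairwise distinct parallel hyperplanes. So $f$ has $O(n^{(r-1)/2})$ zeros on $\sL_{n}$ in any cube of side $\sqrt{n}$, with a constant depending only on $\deg f$. By \eqref{Eq:Local}, this change costs $O(n^{-(u+1)/2})$.

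Second, we sum over those $\lambda$ for which $\lambda-\eta$ is dominant. This only affects slabs of width $O(l)$ around the walls, and costs $O(ln^{-(u+1)/2})$.

Split what remains into cosets of $N\sL$, on which $\tilde{\kappa}(-,n)$ is constant. As $\omega$ is orthogonal to all coroots, each part is a Riemann sum for $\phi$ over the dominant chamber, of mesh $O(n^{-1/2})$. The total is $(n-l)^{-u/2}(c_{J}\bar{\kappa}(n)+O(n^{-1/2}))$. Since $(n-l)^{-u/2}=n^{-u/2}(1+O(l/n))$, we get \eqref{Eq:Single}.

\textit{Step 4: Summation.} We count projective summands in \eqref{Eq:Telescope}. The last term, together with the terms having $k(j+1)>n/2$, has dimension $O(d^{n}e^{-cn})$ for some $c>0$. To the other terms we apply \eqref{Eq:Single}, by linearity, with $U=WR^{j}$ and $l=k(j+1)$. The errors are summable because $\theta<d^{k}$. We obtain
\[
b_{n}^{J}=d^{n}n^{-u/2}\Big(c_{J}\bar{\kappa}(n)\cdot\varepsilon\dim W\sum_{j\geq 0}\theta^{j}d^{-k(j+1)}+O(n^{-1/2})\Big).
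\]
The factor after $c_{J}\bar{\kappa}(n)$ equals $\varepsilon\dim W/(d^{k}-\theta)=1/\dim\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
By Lemma~\ref{L:Dichotomy} we can assume that $X$ is Schur finite. Then (i) is Theorem~\ref{T:Finite}, (ii) is Theorem~\ref{T:Structure}, and (iv) is Theorem~\ref{T:Polya}.

For (iii), the number $b_{n}$ is the finite sum of the $b_{n}^{J}$, and cells with $V_{J}=0$ do not contribute for $n\geq 1$. Let $h$ be the sum of the $h_{J}$ over the cells with $\beta_{J}=\beta$ and $u_{J}=u$. By Theorem~\ref{T:Asymptotic}, every other cell contributes $O(n^{-(u+1)/2}\beta^{n})$.
\end{proof}

\begin{Example}
For a finite group $H$ without nontrivial scalars we have $c_{J}=1$, and $\Lambda$ is the regular representation. So $h_{J}=\sum_{L}\dim L/|H|$, summed over the simple modules, which is the formula of \cite{CEO}.

For the free modules in Example~\ref{E:Intro} we have $K=\{1,z\}$, $\dim\Lambda=8$ and $\bar{\kappa}=2$. So $h_{J}=\frac{1}{4}$.

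For $\mathrm{SL}_{2}$ acting on $\C^{2}$ we have $\dim\Lambda=\bar{\kappa}=u_{J}=1$ and $c_{J}=\sqrt{2/\pi}$. This agrees with $b_{n}=\binom{n}{\lfloor n/2\rfloor}$.
\end{Example}

\begin{Example}
For the orthogonal group $\mathrm{O}_{2}$ acting on $\C^{2}$, and $n$ even, we have $b_{n}=2^{n-1}+\frac{1}{2}\binom{n}{n/2}$. Here $u=0$ and $h=\frac{1}{2}$, and the relative error is of exact order $n^{-1/2}$. So the error term in Theorem~\ref{T:Main} cannot be improved in general.
\end{Example}

\end{document}
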